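# Large-degree asymptotics of the Gromov–Witten invariants of the quintic threefold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, in every genus, the large-degree asymptotic formula for the Gromov–Witten and Gopakumar–Vafa invariants of the quintic threefold predicted by Candelas–de la Ossa–Green–Parkes and Bershadsky–Cecotti–Ooguri–Vafa. The main step is to show that the conifold point is the only singularity of the mirror map on its closed disc of convergence. This proves a conjecture of Krattenthaler and Rivoal, and we also prove their moment conjecture. The method extends Dyachenko and Karp's boundary-value approach from ratios of Gauss functions to ratios of hypergeometric Wronskians.

## 1. Introduction

### The problem and previous results

Let $N_{g,d}$ and $n_{g,d}$ be the genus $g$, degree $d$ Gromov–Witten and Gopakumar–Vafa invariants of a smooth quintic threefold. It was predicted in [CdGP] for $g=0$, and in [BCOV, (7.8)] for all $g$, that
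$$N_{g,d}\sim \mathrm{const}\cdot d^{2g-3}(\log d)^{2g-2}e^{Td}\qquad(d\to\infty),$$
where $e^{-T}$ is the value of the canonical coordinate $Q$ at the conifold point. Alexandrov, Klemm and Pioline [AKP] recently computed the predicted constants and tested them numerically. These derivations are local at the conifold point. A proof must also exclude all other singularities in $|Q|\le e^{-T}$.

The best rigorous results that I know of are the following.

* The generating series are known in genus zero [Gi, LLY] and genus one [Z1]. In higher genus they have a polynomial structure [CGL1, CGL2], which gives $|N_{g,d}|\le C_g^{\,d}$.
* Chang, Guo, You and Zhang [CGYZ] proved the conifold gap, a local statement at the conifold point.
* Krattenthaler and Rivoal [KR] proved that the radius of convergence of the mirror map is at most $e^{-T}$, and conjectured equality. This is not automatic: they also show that for equations of order at most three the radius is governed by the point at infinity.
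* Asymptotics in all genera are known for $\mathbb P^2$ [GTX]; see [Z2] for the earlier history.

### New results

Put $u_m=(5m)!/(m!^5\,5^{5m})$ and
$$T=5\log5-\frac{5\sum_{m\ge1}u_m\left(\frac1{m+1}+\dots+\frac1{5m}\right)}{\sum_{m\ge0}u_m}\approx7.591 .$$

**Theorem 1.** *Let $K_0=1$ and $K_g=|B_{2g}|/\big(2g\,(2g-2)!\big)$ for $g\ge1$, where $B_{2g}$ is the Bernoulli number. For each $g\ge0$, as $d\to\infty$,*
$$N_{g,d}=K_g\left(\frac{T\,d\log d}{4\pi^2}\right)^{2g-2}\frac{e^{Td}}{d}\left(1+O\Big(\frac{\log\log d}{\log d}\Big)\right).$$
*The same formula holds for $n_{g,d}$. In particular, both are positive for all large $d$.*

The enumerative inputs are stated in §7. For $g\ge2$ they include the preprint [CGYZ], which is used only to evaluate the leading constant. Theorems 2 and 3 use no enumerative input.

Let $a=(a_1,\dots,a_n)\in(0,1)^n$, $\alpha=\sum a_j$ and $\theta=z\,d/dz$. Let $\mathbb H$ be the upper half-plane and $\Lambda=\mathbb C\setminus[1,\infty)$. Define
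$$\mathcal L=\theta^n-z\prod_j(\theta+a_j),\qquad c(s)=\prod_j\frac{\Gamma(a_j+s)}{\Gamma(a_j)\Gamma(1+s)},\qquad f_j=\partial_s^j\Big|_{s=0}\sum_{m\ge0}c(m+s)z^{m+s}.$$
Put $t=f_1/f_0$. The *canonical coordinate* is $Q=e^t$, and its inverse $z(Q)$ is the *mirror map*. Call $a$ *symmetric* if the multiset $\{a_j\}$ equals $\{1-a_j\}$. The quintic corresponds to $a=(\frac15,\frac25,\frac35,\frac45)$.

**Theorem 2.**

1. *For every $a$, $Q(z)=z\int_{[0,1]}(1-xz)^{-1}d\chi(x)$ for a positive measure $\chi$ with $\chi((0,1))>0$.*
2. *If $a$ is symmetric and $n\ge3$, then $Q$ is univalent on $\Lambda$.*
3. *Let $a$ be symmetric, $n\ge4$ and $Q_c=Q(1)$. For some $\varepsilon>0$, $z(Q)$ maps*
$$\mathcal D=\{|Q|<Q_c+\varepsilon,\ Q\ne Q_c,\ |\arg(Q-Q_c)|>\pi/4\}$$
*holomorphically into $\Lambda$. It tends to $1$ at $Q_c$ and is singular there.*

Up to rescaling $z$, the family studied in [KR] consists of symmetric tuples. Part 3 therefore proves their Conjecture 1.7: the radius of convergence is $Q_c$, and $Q_c$ is the only singularity on the circle. By part 1, for $m>r$ the coefficient of $z^m$ in $(z-1)^rQ(z)$ is $\int x^{m-r-1}(1-x)^rd\chi>0$. This is their Conjecture 1.9. We do not prove their Conjecture 1.8 on the exact sign pattern of the coefficients of $z(Q)$.

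Both theorems rest on a positivity result. Write $\operatorname{Wr}(y_1,\dots,y_k)=\det(\theta^{i-1}y_j)$, with the empty Wronskian equal to $1$. Set
$$W_k=\operatorname{Wr}(f_0,\dots,f_{k-1}),\qquad I_0=f_0,\qquad I_k=\frac{W_{k+1}W_{k-1}}{k\,W_k^2}\quad(1\le k\le n).$$
In particular $I_1=\theta t$. For projective hypersurfaces these series, with their product and symmetry relations, were studied in [ZZ].

**Theorem 3.** *For every $a$, the functions $I_0,\dots,I_n$ are holomorphic and zero-free on $\Lambda$ and positive on $(-\infty,1)$. On $\mathbb H$, with arguments continued from $(-\infty,1)$,*
$$\arg I_k\ge0,\qquad \sum_{k=0}^n\arg I_k=\arg\frac1{1-z}.$$

### Method

Dyachenko and Karp [DK] use a bilinear identity to factor the imaginary part of a ratio of Gauss functions on its branch cut. Its sign then yields Nevanlinna properties and integral representations of the ratio. We apply this idea to ratios of Wronskians in §4. In §5 we compare the arguments of these ratios by a maximum principle for convexity in the index $k$, in the spirit of Korevaar [Ko].

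## 2. Preliminaries

Values on the real axis are boundary values from $\mathbb H$ unless stated otherwise. The sign $\doteq$ means equality up to a nonzero constant factor. For the classical Wronskian facts used below, see [Co, Ch. 3].

### Basic identities

Applying $\mathcal L$ to the series defining the $f_j$ gives $s^nc(s)z^s$. Hence $f_0,\dots,f_{n-1}$ form a basis of solutions of $\mathcal L$, and $\mathcal Lf_n=n!$. Unitriangular column operations remove the logarithms from $W_k$. So $W_k$ is holomorphic on $\Lambda$ and real on $(-\infty,1)$, with $W_k(0)=\prod_{j<k}j!$. Abel's formula and $\mathcal Lf_n=n!$ give
$$W_n=W_n(0)(1-z)^{-\alpha},\qquad W_{n+1}=\frac{n!\,W_n}{1-z}.\tag{1}$$
It follows that $I_k(0)=1$ and $I_0\cdots I_n=1/(1-z)$.

We have $c(s)=\mathbb E X^s$, where $X$ is a product of independent $\mathrm{Beta}(a_j,1-a_j)$ variables. The density $\rho$ of $X$ is positive and continuous on $(0,1)$. For a polynomial $P(v)$ put
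$$\Phi_P(z)=\mathbb E\,\frac{P(\log zX)}{1-zX},$$
so that $f_j=\Phi_{v^j}$. Then
$$\operatorname{Im}f_0>0\text{ on }\mathbb H,\qquad \operatorname{Im}f_0(x)=\pi\rho(1/x)/x>0\quad(x>1).\tag{2}$$
For $j\ge1$ the pole cancels, so $f_j$ is holomorphic on $\mathbb C\setminus(-\infty,0]$ and real on $(0,\infty)$. Put
$$D_k=(-1)^k\operatorname{Wr}(f_1,\dots,f_k)\qquad(0\le k\le n).$$
Near $0$, $f_j$ is a monic polynomial of degree $j$ in $\log z$, plus $O(z\log^jz)$. Hence
$$D_k\sim W_k(0)(-\log z)^k\qquad(z\to0).\tag{3}$$

For a list of functions $\mathbf y$,
$$\operatorname{Wr}(\mathbf y,u)\,\theta\operatorname{Wr}(\mathbf y,v)-\operatorname{Wr}(\mathbf y,v)\,\theta\operatorname{Wr}(\mathbf y,u)=\operatorname{Wr}(\mathbf y)\operatorname{Wr}(\mathbf y,u,v),\tag{4}$$
$$\operatorname{Wr}(\mathbf y,u,w)\operatorname{Wr}(\mathbf y,v)-\operatorname{Wr}(\mathbf y,v,w)\operatorname{Wr}(\mathbf y,u)=\operatorname{Wr}(\mathbf y,u,v)\operatorname{Wr}(\mathbf y,w).\tag{5}$$
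Both reduce to the case of an empty list by applying the monic operator that annihilates $\mathbf y$. For $R_k=W_k/D_k$, identity (4) with $\mathbf y=(f_1,\dots,f_{k-1})$ gives
$$\theta R_k=D_{k-1}W_{k+1}/D_k^2\qquad(1\le k\le n).\tag{6}$$

### Duality

A superscript $\vee$ refers to the parameters $1-a_j$. In the variable $\log z$, the adjoint of $\mathcal L$ is $(-1)^n\mathcal L^\vee$. So a basis $y_1,\dots,y_n$ of $\ker\mathcal L$ gives a basis
$$y_i^*=\frac{(-1)^{n-i}\operatorname{Wr}(y_1,\dots,\widehat{y_i},\dots,y_n)}{(1-z)\operatorname{Wr}(y_1,\dots,y_n)}$$
of $\ker\mathcal L^\vee$. The pairing $\langle y_i,y_j^*\rangle=\delta_{ij}$ is independent of the basis and is preserved by analytic continuation. For a $k$-dimensional space $U$ of solutions, the formula for complementary Wronskians reads
$$\operatorname{Wr}(U)\doteq(1-z)^{n-k-\alpha}\operatorname{Wr}(U^\perp).\tag{7}$$
The monodromy at $0$ is a single Jordan block. Its only invariant $k$-dimensional subspace is $U_k=\operatorname{span}(f_0,\dots,f_{k-1})$. Therefore
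$$U_k^\perp=U_{n-k}^\vee .\tag{8}$$

### Behaviour at infinity

Suppose $a_1<\dots<a_n$. For $z=e^{i\pi}x$ with $x>0$, and small $s$, Mellin inversion gives
$$\mathbb E\frac{(zX)^s}{1-zX}=\frac{e^{i\pi s}}{2\pi i}\int_{\operatorname{Re}\zeta=-a_1/2}\frac{\pi\,c(\zeta)\,x^\zeta}{\sin\pi(s-\zeta)}\,d\zeta .$$
Differentiate in $s$ and close the contour to the left. Since $c$ has zeros of order $n$ at the negative integers, for $|z|>1$ and $j<n$ we obtain
$$f_j=\sum_{r=1}^n\gamma_r\,\kappa^{(j)}(a_r)\,\varphi_r(z),\tag{9}$$
where
$$\kappa(x)=\frac{\pi e^{i\pi x}}{\sin\pi x},\qquad \gamma_r=\frac{\prod_{l\ne r}\Gamma(a_l-a_r)}{\Gamma(1-a_r)^n\prod_l\Gamma(a_l)},\qquad \varphi_r=\sum_{m\ge0}\frac{(a_r)_m^n\,z^{-a_r-m}}{\prod_l(1+a_r-a_l)_m}.$$
For $j=n$ one adds a convergent series in $1/z$ with no constant term.

We have $\kappa=\pi\cot\pi x+i\pi$ and $\kappa'=-\kappa(\kappa-2\pi i)=-\pi^2/\sin^2\pi x$. Thus $\kappa^{(j)}/\kappa$ and $\kappa^{(j+1)}/\kappa'$ are polynomials in $\kappa$ of exact degree $j$, with real leading coefficients. The differences $\kappa(a_r)-\kappa(a_l)$, $r\ne l$, are real and nonzero. The Cauchy–Binet and Vandermonde formulas now give, for $k\le n$ and $z\to\infty$ in $\overline{\mathbb H}$,
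$$W_k\sim w_k(-z)^{-(a_1+\dots+a_k)},\qquad D_k\sim w_k'\,z^{-(a_1+\dots+a_k)},\qquad w_k,w_k'\in\mathbb R\setminus\{0\}.\tag{10}$$
Here $-z=e^{-i\pi}z$, and the leading terms come from $\varphi_1,\dots,\varphi_k$.

## 3. Positivity on the real axis

Throughout this section $a_1<\dots<a_n$.

**Lemma 4.** *$W_k>0$ on $(-\infty,0]$ for $k\le n$.*

*Proof.* By (1) this holds for $k=n$, which settles $n=1$. We use induction on $n$. Fix $a_1,\dots,a_{n-1}$ and let $a_n$ vary in $J=(a_{n-1},1]$. Each $W_k$ is jointly continuous in $a_n$ and $z$. Let $E\subset J$ be the set where the assertion holds. At $a_n=1$, the functions $c$ and $f_j$ are those of $(a_1,\dots,a_{n-1})$. So $1\in E$ by induction.

*$E$ is open.* As $a_n\to1$ we have $\gamma_n=O((1-a_n)^n)$ and $\kappa^{(j)}(a_n)=O((1-a_n)^{-j-1})$. Hence all coefficients in (9) are locally bounded on $J$. For $k<n$, the constant $w_k$ is continuous and nonzero on $J$. So the asymptotic formula for $W_k$ in (10) is locally uniform in $a_n\in J$. Together with continuity on compact intervals, this gives openness.

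*$E$ is closed.* Take a limit of points of $E$. Let $o_k$ be the order of vanishing of the limiting $W_k$ at some $x_0<0$. By (4),
$$\theta\,\frac{\operatorname{Wr}(f_0,\dots,f_{k-2},f_k)}{W_k}=\frac{W_{k-1}W_{k+1}}{W_k^2}\qquad(1\le k<n).$$
The right side is positive for parameters in $E$. Integrate over a small interval around $x_0$ whose endpoints are not zeros of the limiting $W_k$. The integrals stay bounded, so by Fatou's lemma the limiting right side is integrable. Hence $2o_k\le o_{k-1}+o_{k+1}$. Since $o_0=o_n=0$, all $o_k$ vanish.

Thus $E=J$. ∎

Let $h_j=\Phi_{v(v-2\pi i)(v-\pi i)^j}$ and $G_k=\operatorname{Wr}(h_0,\dots,h_{k-1})$. These functions are real on $(-\infty,0)$.

**Lemma 5.** *For $k\le n$, $D_k>0$ on $(0,\infty)$ and $G_k\ne0$ on $(-\infty,0)$.*

*Proof.* Let $(\mathcal Sy)(z)=\int_0^\infty y(x)(x+z)^{-1}dx$. If a real continuous $y$ has at most $k-1$ zeros on $(0,\infty)$, then so does $\mathcal Sy$, counting multiplicity. Indeed, zeros $z_1,\dots,z_k$ of $\mathcal Sy$ would give
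$$\int_0^\infty \frac{y(x)p(x)}{\prod_l(x+z_l)}\,dx=0\qquad\text{whenever }\deg p<k.$$
This is impossible when $p$ changes sign exactly where $y$ does.

Put
$$y_j(x)=\Phi_{(v-\pi i)^j}(-x)=\mathbb E\frac{(\log xX)^j}{1+xX}.$$
The successive Wronskians of $y_0,\dots,y_{n-1}$ are $W_k(-x)>0$. By Pólya's generalized Rolle theorem, every nontrivial real combination of $y_0,\dots,y_{k-1}$ has at most $k-1$ zeros on $(0,\infty)$.

For small $s$,
$$\mathcal S\Big[\frac{x^s}{1+x}\Big]=\frac{\pi}{\sin\pi s}\,\frac{1-z^s}{1-z},\qquad \mathcal S\Big[\frac{1-x^s}{1-x}\Big]=\frac1{1+z}\left(\frac{\pi(z^s-\cos\pi s)}{\sin\pi s}-\log z\right).$$
The last bracket vanishes at $\log z=\pm\pi i$. Expand in $s$ and average over $X$, using that $\mathcal S$ commutes with dilations. This shows that $\mathcal S$ maps
$$\operatorname{span}_{\mathbb R}(y_0,\dots,y_{k-1})\to\operatorname{span}_{\mathbb R}(f_1,\dots,f_k)\to\operatorname{span}_{\mathbb R}\big(h_0(-x),\dots,h_{k-1}(-x)\big).$$
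The bound on zeros makes each map in turn injective, and hence bijective. So no nontrivial combination in the last two spaces has a $k$-fold zero, and their Wronskians do not vanish. The sign of $D_k$ follows from (3). ∎

**Lemma 6.** *Suppose also $\alpha\notin\mathbb Z$. For $1\le k\le n$, $W_k>0$ on $(0,1)$, and*
$$W_k/W_{k-1}\sim b_k(1-z)^{-e_k}\qquad(z\to1\text{ in }\overline{\mathbb H}),$$
*where $b_k>0$ and $0\le e_1\le\dots\le e_n\le1$.*

*Proof.* For $1\le k<n$, (6) reads
$$\theta R_k=\frac{D_{k-1}D_{k+1}}{D_k^2}\,R_{k+1}.$$
By Lemma 5 the coefficient is analytic and positive on $(0,\infty)$. Also $R_k(0+)=0$ by (3), and $R_n>0$ on $(0,1)$ by (1). By downward induction, $R_k$ is positive and increasing on $(0,1)$.

Integrating the same equations near $1$, starting from (1), shows that $R_k$ is asymptotic to a positive multiple of $(1-z)^{-\epsilon_k}$, where $\epsilon_k=\max(\alpha-n+k,0)$. Take $e_k=\epsilon_k-\epsilon_{k-1}$. ∎

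## 4. Boundary values on the cuts

Call $a$ *generic* if $a_1<\dots<a_n$ and $\alpha\notin\mathbb Z$. We assume this in Lemmas 7 and 8 and Proposition 9.

**Lemma 7.** *For $1\le k\le n$, $\operatorname{Im}(W_k\overline{W_{k-1}})$ has no zero on $(1,\infty)$, and $\operatorname{Im}(D_k\overline{D_{k-1}})$ has no zero on $(-\infty,0)$.*

*Proof.* For $k=1$ use (2), and the identity $\operatorname{Im}f_1=\pi f_0>0$ on $(-\infty,0)$. Let $k\ge2$.

On $(-\infty,0)$, apply (5) with $\mathbf y=(h_0,\dots,h_{k-3})$, $u=f_1$, $v=\overline{f_1}=f_1-2\pi if_0$ and $w=h_{k-2}$. The polynomial defining $h_j$ is monic of degree $j+2$ and vanishes at $0$. Unitriangular changes of basis therefore give
$$\operatorname{Im}(D_k\overline{D_{k-1}})=\pm\pi\,W_kG_{k-1}.$$
This is nonzero by Lemmas 4 and 5.

On $(1,\infty)$, apply (5) with $\mathbf y=(f_1,\dots,f_{k-2})$, $u=f_0$, $v=\overline{f_0}$ and $w=f_{k-1}$:
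$$2i\operatorname{Im}(W_k\overline{W_{k-1}})=\pm D_{k-1}\operatorname{Wr}(f_1,\dots,f_{k-2},f_0,\overline{f_0}).\tag{11}$$
The $k$ functions in the last Wronskian span $U=U_{k-1}^++U_{k-1}^-$, where $\pm$ denotes continuation from $(0,1)$ through the upper or lower half-plane.

These functions are independent. Indeed, (9) gives $f_0-\overline{f_0}=2\pi i\sum\gamma_r\varphi_r$. Elements of $U_{k-1}^+$ have the form $\sum\gamma_rP(\kappa(a_r))\varphi_r$ with $\deg P<n$ and $P(0)=0$. Such a $P$ cannot take the value $2\pi i$ at $n$ distinct points.

Thus $\dim U^\perp=n-k$. By (8),
$$U^\perp=U_{n-k+1}^{\vee+}\cap U_{n-k+1}^{\vee-}.$$
This space contains $f_1^\vee,\dots,f_{n-k}^\vee$, which are holomorphic at $1$, so it is spanned by them. By (7), the last Wronskian in (11) is a nonzero multiple of $(z-1)^{n-k-\alpha}D_{n-k}^\vee$. Lemma 5, applied to $a$ and to its dual, completes the proof. ∎

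Define
$$p_k=W_k/W_{k-1}\quad(1\le k\le n+1),\qquad r_k=D_{k-1}/D_k\quad(1\le k\le n).$$

**Lemma 8.** *All $p_k$ and $r_k$ map $\mathbb H$ holomorphically into $\mathbb H$.*

*Proof.* This is clear for $p_{n+1}=n!/(1-z)$. Let $k\le n$, and assume inductively that $W_{k-1}$ has no zero in $\mathbb H$. By Lemmas 4, 6 and 7, $p_k$ is continuous on $\overline{\mathbb H}\setminus\{1\}$ and positive on $(-\infty,1)$.

By (10), $p_k$ is asymptotic at infinity to a positive multiple of $(-z)^{-a_k}$. So $p_k\to0$ there, and Lemma 7 gives $\operatorname{Im}p_k>0$ on all of $(1,\infty)$. Near $1$, Lemma 6 gives $\operatorname{Im}p_k\ge-o(|1-z|^{-1})$. The Phragmén–Lindelöf principle now yields $\operatorname{Im}p_k>0$ on $\mathbb H$. In particular $W_k$ has no zero in $\mathbb H$.

The same induction applies to $1/r_k$. It is positive on $(0,\infty)$, is $O(|\log z|)$ at $0$, and is asymptotic at infinity to a positive multiple of $z^{-a_k}$. By Lemma 7 its imaginary part is negative on $(-\infty,0)$, and hence on $\mathbb H$. ∎

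## 5. Ordering the arguments

For $1\le k\le n$ put
$$\mu_k=\arg p_k+\arg r_k,\qquad \sigma_k=\mu_1+\dots+\mu_k=\arg R_k,\qquad\sigma_0=0 .$$
These are bounded harmonic functions on $\mathbb H$, and they extend harmonically across $\mathbb R\setminus\{0,1\}$. Their boundary values are:

* $\mu_k=0$ on $(0,1)$;
* $\mu_k=\arg p_k\in(0,\pi)$ on $(1,\infty)$;
* $\mu_k=\arg r_k\in(0,\pi)$ on $(-\infty,0)$.

Let $\eta_k=\theta\log R_k$. Then $\eta_0=0$, and $\eta_k=r_kp_{k+1}$ for $1\le k\le n$ by (6). With the convention $\mu_{n+1}=\pi$, for $1\le k\le n$ we get
$$\arg\eta_k=\mu_{k+1}\ \text{ on }(1,\infty),\qquad \arg\eta_k=\mu_k\ \text{ on }(-\infty,0).\tag{12}$$

**Proposition 9.** *$\mu_1\le\mu_2\le\dots\le\mu_n$ on $\mathbb H$.*

*Proof.* We show that $\sigma_k$ is convex in $k$. For $0\le j<k<l\le n$, write $k=\lambda j+(1-\lambda)l$ and set
$$H_{jkl}=\sigma_k-\lambda\sigma_j-(1-\lambda)\sigma_l .$$
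By (3), Lemma 6 and (10),
$$\mu_k\to0\text{ at }0,\qquad \mu_k-e_k\arg\frac1{1-z}\to0\text{ at }1,\qquad \mu_k\to\pi a_k\text{ at }\infty .$$
The sequences $e_k$ and $a_k$ are nondecreasing. Hence $\limsup H_{jkl}\le0$ at these three points. Also $H_{jkl}=0$ on $(0,1)$.

Suppose that the supremum $M$ of $H_{jkl}(z)$, over all triples and all $z\in\mathbb H$, is positive. By the maximum principle it is attained at some $z_0\in(-\infty,0)\cup(1,\infty)$.

We choose the triple as follows. Let $\hat\sigma$ be the greatest convex minorant of the sequence $\sigma_0(z_0),\dots,\sigma_n(z_0)$. Choose $k$ maximizing $\sigma_k-\hat\sigma_k$. Let $j<k<l$ be the nearest indices at which $\sigma=\hat\sigma$. This triple maximizes $H_{jkl}(z_0)$, so $H_{jkl}(z_0)=M$.

Let $m$ be the slope of $\hat\sigma$ on $[j,l]$. It is an average of the $\mu$'s, so $0<m<\pi$. The sequence $\sigma_\nu-m\nu$ has global minima at $j$ and $l$, and its maximum on $[j,l]$ is at $k$. Hence at $z_0$,
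$$\mu_j\le m\le\mu_{j+1},\qquad \mu_l\le m\le\mu_{l+1},\qquad \mu_{k+1}\le m\le\mu_k,\tag{13}$$
where the inequality involving $\mu_j$ is omitted if $j=0$.

Write $H=H_{jkl}=\operatorname{Im}\Psi$, where $\Psi=\log R_k-\lambda\log R_j-(1-\lambda)\log R_l$. At $z_0$ we have $\partial_xH=0$, and $\partial_yH<0$ by Hopf's lemma. So $\Psi'(z_0)<0$, and
$$Z:=\lambda\eta_j+(1-\lambda)\eta_l-\eta_k=-z_0\Psi'(z_0)$$
is real and has the sign of $z_0$. Consider $\operatorname{Im}(e^{-im}Z)=-Z\sin m$.

If $z_0>1$, this number is negative. But by (12) it equals
$$\lambda|\eta_j|\sin(\mu_{j+1}-m)+(1-\lambda)|\eta_l|\sin(\mu_{l+1}-m)-|\eta_k|\sin(\mu_{k+1}-m),$$
which is nonnegative by (13).

If $z_0<0$, the number is positive. But by (12) it equals
$$\lambda|\eta_j|\sin(\mu_j-m)+(1-\lambda)|\eta_l|\sin(\mu_l-m)-|\eta_k|\sin(\mu_k-m),$$
where the first term is absent if $j=0$. This is nonpositive by (13).

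Both cases are contradictory, so $M\le0$. ∎

**Proof of Theorem 3.** Let $a$ be generic. We have $I_0=p_1$, and $I_k=p_{k+1}/(kp_k)$ for $k\ge1$. By Lemmas 4, 6 and 8 and reflection, these functions are holomorphic and zero-free on $\Lambda$ and positive on $(-\infty,1)$.

For $k\ge1$, the bounded harmonic function $\arg I_k$ vanishes on $(-\infty,1)$ and equals $\mu_{k+1}-\mu_k\ge0$ on $(1,\infty)$. So it is nonnegative on $\mathbb H$. For $k=0$ use (2). The formula for the sum follows from $I_0\cdots I_n=1/(1-z)$.

After reordering, any $a$ is a limit of generic tuples. The $W_k$ converge locally uniformly on $\Lambda$, and $W_k(0)\neq0$ does not depend on $a$. By Hurwitz's theorem the limits are zero-free, and the inequalities pass to the limit. ∎

## 6. The mirror map: proof of Theorem 2

**Part 1.** We use the following criterion [LP, Theorem 1]. A function that is holomorphic on $\Lambda$, nonnegative on $(-\infty,1)$, and has nonnegative imaginary part on $\mathbb H$ equals $\int_{[0,1]}(1-xz)^{-1}d\nu(x)$ for a finite positive measure $\nu$.

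By Theorem 3 this applies to $I_1$, and $\nu$ has mass $I_1(0)=1$. Integrating $\theta\log Q=I_1$ gives
$$\frac{Q(z)}z=Q'(0)\exp\Big(-\int\log(1-xz)\,d\nu(x)\Big).$$
This function has argument in $[0,\pi)$ on $\mathbb H$. The criterion applies again and gives $\chi$.

On $(0,1)$ we have $f_1<0<f_0$, so $Q<1$. Hence $\chi$ has no atom at $1$. It is not concentrated at $0$, because $I_1'(0)=a_1\cdots a_n\sum(a_j^{-1}-1)>0$. Thus $\chi((0,1))>0$.

**Part 2.** For symmetric $a$ we have $\alpha=n/2$, and (7) and (8) give $W_k\doteq(1-z)^{n/2-k}W_{n-k}$. With (1), this implies $I_k=I_{n-k}$ for $0\le k\le n$. When $n\ge3$ the indices $0,1,n-1,n$ are distinct. So Theorem 3 and (2) give
$$0\le\arg I_1\le\frac\pi2-\arg f_0<\frac\pi2\qquad\text{on }\mathbb H.\tag{14}$$
Thus the derivative of $u\mapsto t(e^u)$ has positive real part on the convex strip $0<\operatorname{Im}u<\pi$. It follows that $t$ is injective on $\mathbb H$.

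By part 1, $\operatorname{Im}t\ge\arg z>0$. By (14), $\operatorname{Im}t$ increases strictly with $\arg z$, and it equals $\pi$ on the negative axis. So $Q$ maps $\mathbb H$ injectively into $\mathbb H$. By reflection it maps the lower half-plane injectively into itself. On $(-\infty,1)$ it is real, with $Q'=(Q/z)I_1>0$. Hence $Q$ is univalent on $\Lambda$.

**Part 3.** Put $\Delta=1-z$ and $L=\log(1/\Delta)$. The classical expansion at $z=1$ [Bü] is
$$f_0=v_1+\Delta^{n/2-1}v_2\quad(n\text{ odd}),\qquad f_0=v_1+\Delta^{n/2-1}v_2\log\Delta\quad(n\text{ even}),$$
with $v_1,v_2$ holomorphic at $1$ and $v_2(1)\ne0$. For $n=4$, comparison with $c(m)\sim m^{-2}/\prod\Gamma(a_j)$ gives $v_2(1)=\beta:=1/\prod\Gamma(a_j)$.

Recall that $f_1$ is holomorphic and negative at $1$. So $t$ has a limit $-T<0$ there, and $Q_c=e^{-T}$. For the quintic this is the number $T$ of §1. Uniformly for $|\arg\Delta|\le\pi$,
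$$t+T=\begin{cases}-b\,\Delta L+O(\Delta),\quad b=\beta T/f_0(1),&n=4,\\ -b\,\Delta+o(\Delta),\quad b=I_1(1^-)\in[1,\infty),&n\ge5.\end{cases}\tag{15}$$
In both cases $\arg(Q(x\pm i0)-Q_c)\to0$ as $x\downarrow1$.

By (2), $t$ extends analytically across $(1,\infty)$ from $\mathbb H$. By (2) and (14), $\operatorname{Re}I_1>0$ on this interval, except possibly at isolated zeros of $I_1$. Hence
$$|Q(x\pm i0)|\text{ is strictly increasing for }x\ge1.\tag{16}$$

Infinity is a regular singular point with real exponents. So each of $f_0,f_1$ is asymptotic in $\overline{\mathbb H}$ to a single term $\mathrm{const}\cdot z^{-e}\log^mz$, and $t$ has a limit in the Riemann sphere. Since $\operatorname{Im}t$ is bounded, (16) shows that $|Q|$ has a limit in $(Q_c,\infty]$ at infinity.

Every boundary point of $Q(\Lambda)$ is a limit value of $Q$ on the cut or at infinity. For small $\varepsilon$, the boundary points with modulus below $Q_c+\varepsilon$ therefore come from points of the cut near $1$. They lie in the closed sector $|\arg(Q-Q_c)|\le\pi/4$. So the connected set $\mathcal D$ misses the boundary of $Q(\Lambda)$. It contains $0$, and hence $\mathcal D\subset Q(\Lambda)$.

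The value $Q_c$ is not attained in $\Lambda$, since $Q(z)$ is real only for real $z<1$, where $Q<Q_c$. It is a boundary value only at $z=1$. Thus $z(Q)\to1$ as $Q\to Q_c$ in $\mathcal D$.

Finally, suppose that $z(Q)$ were holomorphic at $Q_c$. Then $\Delta\sim\mathrm{const}\cdot(t+T)^m$ for an integer $m\ge1$. For $n=4$ this contradicts (15). For $n\ge5$ it forces $m=1$. Then $t$, and hence $f_0=f_1/t$, would be holomorphic at $1$, which is false. ∎

## 7. The quintic: proof of Theorem 1

Now $a=(\frac15,\frac25,\frac35,\frac45)$ and $\beta=\sqrt5/(4\pi^2)$. Put
$$Y=\frac1\Delta,\qquad \mathcal A=\frac{\theta I_1}{I_1},\qquad \mathcal B_k=\frac{\theta^kI_0}{I_0}\quad(k=1,2,3).$$
Give $Y$ and $\mathcal A$ weight $1$, and give $\mathcal B_k$ weight $k$.

### Cited inputs

The identities in (a)–(c) hold near $Q=0$, with $z=z(Q)$.

**(a) Genus zero** [Gi, LLY].
$$5+\sum_{d\ge1}d^3N_{0,d}Q^d=\frac5{\Delta I_0^2I_1^3}.$$

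**(b) Genus one** [Z1].
$$\sum_{d\ge1}N_{1,d}Q^d=\frac{25}{12}\log\frac{5^5Q}z-\frac{31}3\log I_0-\frac12\log I_1-\frac1{12}\log\Delta .$$

**(c) Polynomial structure** [CGL1, CGL2]. For $g\ge2$,
$$F_g:=\sum_{d\ge0}N_{g,d}Q^d=I_0^{2g-2}\Delta^{g-1}\,\mathcal P_g(\mathcal A,\mathcal B_1,\mathcal B_2,\mathcal B_3,Y),$$
where $\mathcal P_g$ is a polynomial of weight at most $3g-3$. The weight bound comes from the Feynman rule of [CGL2]. That rule expresses $\mathcal P_g$ as a polynomial in $Y$ of degree at most $3g-3$, plus graph terms built from lower genera, which by induction have weight at most $3g-3$.

**(d) Conifold gap** [CGYZ, Theorem 2]. Let $\omega_0=1+O(\Delta^3)$ and $\omega_1=\Delta+\frac7{10}\Delta^2+O(\Delta^3)$ be the solutions of $\mathcal L$ holomorphic at $1$ with these expansions, and put $\tau=\omega_1/\omega_0$. The substitution $I_0\mapsto\omega_0$, $I_1\mapsto\theta\tau$ defines a homomorphism $\iota$ of differential $\mathbb Q(z)$-algebras. For $g\ge2$,
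$$\iota(F_g)=\frac{|B_{2g}|}{5^{g-1}\,2g(2g-2)}\,\tau^{2-2g}+O(1).$$

**(e) Transfer theorem** [FO]. Put $s=1-Q/Q_c$ and $\ell=\log(1/s)$. Suppose that $F$ is holomorphic on $\mathcal D$ and that $F=s^{-\nu}\ell^{\gamma}\big(1+O(\log|\ell|/|\ell|)\big)$ as $s\to0$, with $\nu>0$. Then
$$[Q^d]F=\frac{Q_c^{-d}\,d^{\nu-1}(\log d)^\gamma}{\Gamma(\nu)}\left(1+O\Big(\frac{\log\log d}{\log d}\Big)\right).$$

### Proof

By Theorem 3, the right sides of (a)–(c) are holomorphic functions of $z\in\Lambda$. By Theorem 2, all the generating series therefore continue holomorphically to $\mathcal D$. It remains to find their behaviour as $Q\to Q_c$, when $z\to1$.

Near $z=1$, both $f_0$ and $t$ are convergent power series in $\Delta$ and $\Delta\log\Delta$. Using (15) and differentiating these series, we get
$$s=b\,\Delta L\,(1+O(1/L)),\qquad I_1=bL\,(1+O(1/L)),\qquad bI_0=\beta T+O(\Delta L),\tag{17}$$
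$$\mathcal A=O\Big(\frac1{\Delta L}\Big),\qquad \mathcal B_1=O(L),\qquad \mathcal B_2=O(\Delta^{-1}),\qquad \mathcal B_3=O(\Delta^{-2}).\tag{18}$$
Taking logarithms in the first formula of (17) gives
$$L=\ell+O(\log|\ell|).\tag{19}$$

*Genus zero.* By (a) and (17),
$$\sum_dd^3N_{0,d}Q^d=\frac{5}{\beta^2T^2\,sL^2}\,(1+O(1/L))=\frac1s\Big(\frac{4\pi^2}{TL}\Big)^2(1+O(1/L)).$$

*Genus one.* Apply $Q\,d/dQ=I_1^{-1}\theta$ to (b). By (17) and (18),
$$\sum_ddN_{1,d}Q^d=\frac{25}{12}+\frac1{I_1}\Big(\frac z{12\Delta}-\frac{\mathcal A}2-\frac{31}3\mathcal B_1-\frac{25}{12}\Big)=\frac{1+O(1/L)}{12\,s}.$$

*Genus $g\ge2$.* Let $\xi_g$ be the coefficient of $Y^{3g-3}$ in $\mathcal P_g$. Since $\omega_0$ and $\theta\tau$ do not vanish at $1$, the series $\iota(\mathcal A)$ and $\iota(\mathcal B_k)$ are regular there. Hence
$$\iota(F_g)=\xi_g\Delta^{2-2g}+O(\Delta^{3-2g}),$$
and (d) gives
$$\xi_g=\frac{|B_{2g}|}{5^{g-1}\,2g(2g-2)}.$$
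By (18), every other monomial of weight at most $3g-3$ is $O(\Delta^{3-3g}/L)$. Therefore, using (17),
$$F_g=\xi_g\Big(\frac{I_0}\Delta\Big)^{2g-2}(1+O(1/L))=\frac{|B_{2g}|}{2g(2g-2)}\Big(\frac{TL}{4\pi^2s}\Big)^{2g-2}(1+O(1/L)).$$

In each of the three cases, (19) and (e) give the stated formula for $N_{g,d}$.

*Gopakumar–Vafa invariants.* These are defined by
$$\sum_{g\ge0,\,d\ge1}N_{g,d}\lambda^{2g-2}Q^d=\sum_{g\ge0,\;d,k\ge1}\frac{n_{g,d}}k\Big(2\sin\frac{k\lambda}2\Big)^{2g-2}Q^{kd}.$$
Thus $N_{g,d}=\sum_{k\mid d}k^{2g-3}m_{g,d/k}$, where $m_{g,d}-n_{g,d}$ is a fixed linear combination of the $n_{h,d}$ with $h<g$. Möbius inversion gives $m_{g,d}=N_{g,d}+O(d^{C}e^{Td/2})$ for some $C=C(g)$. By induction on $g$, each $n_{h,d}$ with $h<g$ is $O(N_{g,d}/d^2)$. So $n_{g,d}$ satisfies the same asymptotic formula. ∎
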